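\documentclass{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{algorithm,algorithmic}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\E}{\mathbb{E}}

\title{Sorting under Partial Information\\ with the Optimal Leading Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
In sorting under partial information, one must identify an unknown linear extension of a known poset $P$ by comparing pairs of elements. Let $e(P)$ be the number of linear extensions of $P$, and let $\opt(P)\geq\log e(P)$ be the smallest number of comparisons that suffices in the worst case. If $P$ is given by an acyclic digraph with $n$ vertices and $m$ arcs, the problem can be solved in the optimal time $O(m+n+\log e(P))$, but the known algorithms with this running time are only guaranteed to come within a constant factor of $\opt(P)$.

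We remove this factor. Writing $h$ for the height of $P$, we give:
\begin{enumerate}
\item a deterministic $O(m+n+\log e(P))$ algorithm that performs at most $(1+o(1))\,\opt(P)$ comparisons on every poset;
\item algorithms that perform $\log e(P)+O(n-h)$ comparisons, either deterministically in time $(m+n)^{1+o(1)}$, or in expectation in expected time $O(m+n+\log e(P))$.
\end{enumerate}
The first algorithm matches the best decision tree for $P$ to first order, although the depth of that tree is not known in general. The second result attains the bound that Fredman obtained in 1976 with an exponential-time algorithm, up to the constant in the linear term.
\end{abstract}

\section{Introduction}

\paragraph*{Problem Definition}

A set $V$ of $n$ elements carries a hidden linear order $\leqslant$. We are given an acyclic digraph $D$ on $V$ with $m$ arcs, all of which agree with $\leqslant$, and we must recover $\leqslant$ by comparing pairs of elements. Reachability in $D$ defines a poset $P=(V,\leqslant_P)$. We write $e(P)$ for its number of linear extensions, $h$ for the size of a longest chain, and $\opt(P)$ for the minimum depth of a comparison tree that sorts $P$.

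With logarithms in base $2$, we have $\opt(P)\geq\log e(P)$. This bound is not asymptotically tight. For instance, the ordinal sum of $t$ copies of the three-element poset with a single relation has $\log e(P)=t\log 3$ and $\opt(P)=2t$. The right benchmark for a leading constant is therefore $\opt(P)$.

\paragraph*{Previous Results}

Fredman~\cite{F76} proved that $\opt(P)\leq\log e(P)+2n$, and Kahn and Saks~\cite{KS84} proved that $\opt(P)=O(\log e(P))$. The balancing theorem of Brightwell, Felsner and Trotter~\cite{BFT95} implies $\opt(P)\leq 2.143\log e(P)$; their balance constant was recently improved slightly by Aires, Chan, Pak and Panova~\cite{ACPP26}. Peczarski's Gold Partition Conjecture~\cite{P06} would give the tight bound $\opt(P)\leq\log_\varphi e(P)$, where $\varphi$ is the golden ratio. These strategies rely on counting or sampling linear extensions.

Kahn and Kim~\cite{KK95} reached $O(\log e(P))$ comparisons in deterministic polynomial time. Cardinal, Fiorini, Joret, Jungers and Munro~\cite{CFJJM13} lowered the constant of that algorithm to $9.82$ and gave two $O(n^{2.5})$ algorithms, performing at most $15.09\log e(P)$ and $(1+\varepsilon)\log e(P)+O_\varepsilon(n)$ comparisons respectively.

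Later work settled the running time. Haeupler, Hlad\'ik, Iacono, Rozho\v{n}, Tarjan and T\v{e}tek~\cite{HHIRTT25} sort in time $O(m+n+\log e(P))$ with $O(\log e(P))$ comparisons. Van der Hoog, Rotenberg and Rutschmann~\cite{HRR25} found a simpler algorithm with the same bounds. Rutschmann~\cite{R26} showed that, after linear preprocessing, the sorting itself can be done in time $O(\log e(P))$. All three results lose an unspecified constant factor in the number of comparisons.

\paragraph*{Contribution}

Our main result is that optimal time is compatible with the optimal leading constant, poset by poset.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm for sorting under partial information that runs in time $O(m+n+\log e(P))$ and performs at most
$$\Big(1+O\Big(\frac{1}{\log\log\log n}\Big)\Big)\,\opt(P)$$
comparisons.
\end{theorem}

There is no additive term, and $\opt(P)$ may be arbitrarily small compared to $n$. Treating small $n$ by exhaustive search, we obtain for each fixed $\varepsilon>0$ an algorithm with the same running time and at most $(1+\varepsilon)\,\opt(P)$ comparisons on all posets. Any upper bound on $\opt(P)$, present or future, thus becomes algorithmic. In particular, the constants $15.09$ and $9.82$ drop below $2.15$.

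Our second result gives a sharper error term when $\log e(P)$ is large.

\begin{theorem}\label{thm:fredman}
A poset can be sorted with $\log e(P)+O(n-h)$ comparisons
\begin{enumerate}[(a)]
\item by a deterministic algorithm with preprocessing time $(m+n)^{1+o(1)}$ and sorting time $O(n+\log e(P))$;
\item in expectation, for every hidden order, by a randomized algorithm with expected running time $O(m+n+\log e(P))$.
\end{enumerate}
\end{theorem}

The term $O(n-h)$ in (a) cannot be improved. Take the ordinal sum of $t$ copies of a chain of size $2^j$ together with an isolated element, where $j\geq1$. Then $n-h=t$ and $\opt(P)-\log e(P)=t(j+1-\log(2^j+1))>0.41t$. Table~\ref{tab:results} compares the results.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|}
\hline
Algorithm & Total time & Comparisons\\
\hline\hline
\cite{CFJJM13} & $O(n^{2.5})$ & $(1+\varepsilon)\log e(P)+O_\varepsilon(n)$\\
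\cite{CFJJM13} & $O(n^{2.5})$ & $15.09\log e(P)$\\
\cite{HHIRTT25,HRR25,R26} & $O(m+n+\log e(P))$ & $O(\log e(P))$\\
\hline\hline
Theorem~\ref{thm:main} & $O(m+n+\log e(P))$ & $(1+o(1))\,\opt(P)$\\
Theorem~\ref{thm:fredman}(a) & $(m+n)^{1+o(1)}$ & $\log e(P)+O(n-h)$\\
Theorem~\ref{thm:fredman}(b) & $O(m+n+\log e(P))$, expected & $\log e(P)+O(n-h)$, expected\\
\hline
\end{tabular}
\caption{Earlier and new bounds.\label{tab:results}}
\end{table}

\paragraph*{Outline and Key Ideas}

An element that has many possible positions can be inserted at nearly its information-theoretic cost. Elements with few possible positions are the ones responsible for the gap between $\log e(P)$ and $\opt(P)$. We confine most of the latter to tiny \emph{pieces}, which we sort by precomputed optimal decision trees, and we insert the remaining \emph{loose} elements afterwards.

To find the pieces, we sort a sparse sample and cut it into windows. An adversary argument shows that $\opt(P)$ is at least the cost of the pieces plus the information carried by the loose elements, up to an error that is logarithmic in the window size for each loose element. For a fixed window size this error may be comparable to $\opt(P)$. We prove that its \emph{sum} over a doubly exponential sequence of window sizes is $O(\log e(P))$, so that some size makes it negligible.

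Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:insertion} analyzes the insertion procedure. The adversary is described in Section~\ref{sec:lower}. Theorems~\ref{thm:main} and~\ref{thm:fredman} are proved in Sections~\ref{sec:main} and~\ref{sec:fredman}. The appendix describes a data structure.

\paragraph*{Other Related Works}

Using optimal decision trees on tiny subproblems, in order to match an optimum that one cannot evaluate, is the idea behind the minimum spanning tree algorithm of Pettie and Ramachandran~\cite{PR02}. Greedy chain decompositions and the special treatment of a longest chain come from~\cite{CFJJM13}, and our insertion procedure is that of~\cite{HRR25}. The shortening of the longest chain in Section~\ref{sec:main}, and the idea of comparing the hidden order with a fixed topological order, appear in~\cite{R26}. The deletion of arcs in Section~\ref{sec:random} is modelled on the sampling technique of Karger, Klein and Tarjan~\cite{KKT95}. Van der Hoog and Rutschmann~\cite{HR24} prove tight trade-offs in a different model, where $P$ is accessed through an oracle.

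\section{Preliminaries}\label{sec:prelim}

\paragraph*{Conventions}

We work on a RAM with words of $\Theta(\log n)$ bits. The \emph{preprocessing} phase of an algorithm ends with its first comparison, and the \emph{sorting} phase is the rest.

We add to $D$ a least element $\bot$ and a greatest element $\top$, joined by arcs to all other elements. This changes none of $e(P)$, $\opt(P)$ and $n-h$, and comparisons with $\bot$ or $\top$ are answered for free. Between elements, the symbol $<$, the words ``largest'' and ``smallest'', intervals such as $(u,v]$, and the rank $\rk(v)$ all refer to the hidden order. A set $Q$ is \emph{convex} if $u<_Pv<_Pu'$ and $u,u'\in Q$ imply $v\in Q$. The induced poset $P[Q]$ is then generated by the arcs of $D$ inside $Q$.

We fix a longest chain $A$, found in time $O(m+n)$, and set
$$B:=V\setminus A,\qquad k:=|B|=n-h,\qquad \ell:=\log e(P).$$
We assume $k\geq1$. The poset splits into $h$ antichains according to height, and these can be permuted independently. Since $i!\geq2^{i-1}$, this gives the known inequality $k\leq\ell$.

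\paragraph*{A Volume Bound}

The next lemma is a form of the interval bounds of~\cite{KK95,CFJJM13}. Its proof follows the volume argument of~\cite{HRR25}.

\begin{lemma}\label{lem:volume}
Let $P'$ be a poset, $U$ a chain of $P'$, $X$ a set of elements disjoint from $U$, and $R\geq0$. Suppose that $x:X\to(0,\infty)$ satisfies $\sum_{v\in C\cap X}x(v)\leq|U\setminus C|+R$ for every chain $C$ of $P'$. Then
$$\sum_{v\in X}\log x(v)\leq\log e(P')+R/\ln2.$$
\end{lemma}

\begin{proof}
Give weight $x(v)$ to $v\in X$ and weight $1$ to each element of $U$. Let $y_v$ be the largest weight of a chain in $U\cup X$ whose top is $v$. By hypothesis, $y_v\leq|U|+R$. Place each $u\in U$ at $y_u$, and each $v\in X$ anywhere in $(y_v-x(v),y_v)$. These placements form a box of volume $\prod_vx(v)$, and almost every one of them induces a linear extension of $P'[U\cup X]$.

The points of $U$ cut $(0,|U|+R+1)$ into $|U|+1$ gaps, whose lengths satisfy $g_i\geq1$ and $\sum_i(g_i-1)=R$. A linear extension that puts $j_i$ elements into the $i$th gap accounts for a volume of at most $\prod_ig_i^{j_i}/j_i!$. For $g\geq1$,
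$$\frac{g^j}{j!}=\sum_{a=0}^j\frac{(g-1)^a}{a!\,(j-a)!}\leq\exp(g-1).$$
Hence $\prod_vx(v)\leq\exp(R)\,e(P'[U\cup X])\leq\exp(R)\,e(P')$.
\end{proof}

Write $\log^+z:=\log\max\{1,z\}$. Call a nonnegative function $x$ on a subset of $B$ \emph{cheap} if $\sum_v\log^+x(v)=O(\ell)$, with an absolute constant. Constants are cheap because $k\leq\ell$, and the sum or product of two cheap functions is cheap. Moreover,
\begin{equation}\label{eq:criterion}
\text{$x$ is cheap whenever }\sum_{v\in C}x(v)=O(|A\setminus C|+k)\text{ for all chains $C$ of $P$.}
\end{equation}
To see this, divide $x$ by the implied constant and apply Lemma~\ref{lem:volume}, with $U=A$ and $R=k$, to the set where the quotient exceeds $1$. In particular, $x$ is cheap if $\sum_vx(v)=O(k)$.

\paragraph*{Searching in a List}

We need finger searches with leading constant $1$. The following lemma is assembled from standard techniques in Appendix~\ref{app:list}. Distances are measured in the current list.

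\begin{lemma}\label{lem:list}
A sorted list of at most $n$ elements, containing $\bot$ and $\top$, can be built and maintained under insertions at known positions in total time $O(n)$, so that the order of two listed elements is available in constant time and the following operations are supported.
\begin{enumerate}[(i)]
\item Given a listed $p$ and $j\geq0$, return in constant time an element at distance $O(2^j)$ after $p$ that is either $\top$ or at distance at least $2^j$.
\item Given listed $p<q$ at distance $d$ and a new element $v\in(p,q)$, locate $v$ with $\log d+O(1)$ comparisons.
\item Given a listed $p$ and a new element $v>p$, locate $v$ with $\log d+O(\log\log4d)$ comparisons, where $d$ is the distance from $p$ to $v$ after insertion.
\end{enumerate}
The searches take constant time per comparison, plus a constant.
\end{lemma}

\section{Insertion Sort}\label{sec:insertion}

Algorithm~\ref{alg:insert} is the algorithm of~\cite{HRR25}, adapted so as to insert only a prescribed set $Z$.

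\begin{algorithm}[h!]
\caption{\textsc{Insert}$(Z)$, for a sorted list $\Lambda\supseteq A$ and a set $Z$ disjoint from it}\label{alg:insert}
\begin{algorithmic}[1]
\FOR{$v\in V\setminus\{\bot\}$, in a topological order of $D$}
\STATE $p(v)\gets$ the largest, over all arcs $uv$, of $u$ if $u$ is listed and $p(u)$ otherwise
\STATE if $v\in Z$, insert $v$ by searching from $p(v)$ as in Lemma~\ref{lem:list}(iii)
\ENDFOR
\end{algorithmic}
\end{algorithm}

By induction, $p(v)$ is the largest element $u$ of $\Lambda\cup Z$ with $u<_Pv$. For $v\in Z$, let $d(v)$ be the distance from $p(v)$ to $v$ just after $v$ is inserted.

\begin{lemma}\label{lem:insert}
We have $\sum_{v\in Z}\log d(v)\leq\ell+k/\ln2$. Consequently, \textsc{Insert}$(Z)$ takes time $O(m+n+\ell)$.
\end{lemma}

\begin{proof}
Let $C$ be a chain of $P$. The intervals $(p(v),v]$ for $v\in C\cap Z$ are pairwise disjoint and avoid $C\cap A$. Thus $\sum_{v\in C\cap Z}d(v)\leq n-|C\cap A|=|A\setminus C|+k$, and Lemma~\ref{lem:volume} applies.
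\end{proof}

By concavity, \textsc{Insert}$(B)$ sorts $P$ with $\ell+O(k\log(2+\ell/k))$ comparisons. This is $(1+o(1))\ell$ when $\ell/k\to\infty$, but loses a constant factor when $\ell=O(k)$.

\section{A Lower Bound on the Optimal Number of Comparisons}\label{sec:lower}

The following lemma lets us add the exact costs of small convex sets to the information-theoretic cost of the other elements.

\begin{lemma}\label{lem:lower}
Let $Q_1<Q_2<\dots<Q_t$ be convex sets of at most $W$ elements each. Let $U$ be their union and $Y:=V\setminus U$. Let $P^*$ be the poset generated by $P$ and the restriction of the hidden order to $U$. Then
$$\opt(P)\geq\sum_i\opt(P[Q_i])+\log e(P^*)-|Y|\log(4W).$$
\end{lemma}

\begin{proof}
Consider a linear extension of $P^*$. The \emph{span} of $Q_i$ is the shortest segment of this extension that contains $Q_i$. The spans are disjoint, and each consists of $Q_i$ and some elements of $Y$. Rearrange each span into three consecutive groups, keeping the order within each group:
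\begin{itemize}
\item its elements of $Y$ that are not above any element of $Q_i$ in $P$;
\item the set $Q_i$;
\item its remaining elements of $Y$.
\end{itemize}
No element of the first group is above an element of a later group in $P$, by transitivity. No element of $Q_i$ is above an element of the third group, by convexity. So the result is a linear extension of $P$ in which each $Q_i$ is contiguous. Let $\mathcal F$ be the set of all results.

To undo the rearrangement, record for each $y\in Y$ whether it was moved, in which direction, and how many elements of $Q_i$ preceded it. This leaves fewer than $2W$ possibilities per element. It only remains to specify how the first and third groups were interleaved in each span, which takes at most $|Y|$ bits in all. Hence $|\mathcal F|\geq e(P^*)/(4W)^{|Y|}$.

Any member of $\mathcal F$ remains a linear extension of $P$ if each $Q_i$ is reordered by an arbitrary linear extension of $P[Q_i]$. An adversary maintains a set $\mathcal F'$, initially $\mathcal F$, and posets $P_i$, initially $P[Q_i]$. A comparison inside $Q_i$ is answered so that $\opt(P_i)$ drops by at most $1$. The outcome of any other comparison depends only on the member of $\mathcal F'$, and is answered so that at least half of $\mathcal F'$ survives. Thus $\log|\mathcal F'|+\sum_i\opt(P_i)$ drops by at most $1$ per comparison. It must be $0$ once the order is determined.
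\end{proof}

\section{Sorting with $(1+o(1))\,\opt(P)$ Comparisons}\label{sec:main}

We may assume that $n$ is large. Set
$$b:=\lfloor(\log n)^{1/5}\rfloor,\qquad K:=\lceil\log^2b\rceil,\qquad \mathcal W:=\{2^{2^i}: i\in\mathbb N,\ K^4\leq2^{2^i}\leq b\},\qquad r:=|\mathcal W|.$$
Then $r=\Theta(\log\log\log n)$. Also $r\leq\log b$, and $r\leq w$ for all $w\in\mathcal W$.

\subsection{The Algorithm}

\paragraph*{The Sample}

Let $V'$ consist of $B$ and, for each $v\in B$, the largest in-neighbor and the smallest out-neighbor of $v$ in $A$. Then $N:=|V'|\leq3k$. The poset $P[V']$ is generated by the arcs inside $B$, the $2k$ arcs just mentioned, and a path through $V'\cap A$. Call this digraph $D'$.

Let $b':=\min\{b,N\}$. Cut a topological order of $D'$ into \emph{blocks} of $b'$ consecutive elements, the last block being possibly shorter. Decompose each block into \emph{greedy chains} by repeatedly removing a longest chain. In each greedy chain, \emph{mark} the elements in positions $K,2K,3K,\dots$ The \emph{sample} $S$ is the set of marked elements of $B$, so that $|S|\leq3k/K$.

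\paragraph*{The Windows}

Run \textsc{Insert}$(S)$ on the list $A$, and let $\Lambda:=A\cup S$ be the resulting sorted list. For $v\in V$, let $\lo(v)$ be the largest $u\in\Lambda$ with $u\leqslant_Pv$, and let $\hi(v)$ be the smallest $u\in\Lambda$ with $v\leqslant_Pu$. For $v\notin\Lambda$, let $\delta(v)$ be the distance from $\lo(v)$ to $\hi(v)$ in $\Lambda$. Let $\mu(v)$ be the number of $u\notin\Lambda$ with $\lo(u)=\lo(v)$. Define
$$s(v):=\max\{\delta(v),\mu(v)\},\qquad f(w):=\sum_{v\notin\Lambda}\min\{1,s(v)/w\}.$$

Choose $w\in\mathcal W$ minimizing $f(w)\log w$. Cut $\Lambda$ into \emph{windows} of $w$ consecutive elements, the first and last being possibly shorter. An element $v$ is \emph{cut} if $\lo(v)$ and $\hi(v)$ lie in different windows. This happens for a fraction $\min\{1,\delta(v)/w\}$ of the $w$ possible offsets of the windows. We choose an offset for which at most $f(w)$ elements are cut.

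\paragraph*{The Pieces}

For each window, consider the set $Q$ of elements $v$ having both $\lo(v)$ and $\hi(v)$ in that window. It is convex, because $\lo$ and $\hi$ are monotone on $P$. Let $W:=3w^2$. If $|Q|\leq W$, then $Q$ is a \emph{piece}. Otherwise the window is \emph{crowded}, and each element of $Q\cap\Lambda$ forms a piece by itself.

Elements in no piece are \emph{loose}, and $X$ denotes the set of loose elements. The pieces are convex and cover $\Lambda$, and their relative order is known.

\begin{algorithm}[h!]
\caption{Sorting with $(1+o(1))\,\opt(P)$ comparisons}\label{alg:main}
\begin{algorithmic}[1]
\STATE find the longest chain $A$ and the sample $S$
\STATE run \textsc{Insert}$(S)$ on the list $A$
\STATE choose $w$ and the windows; determine the pieces and the set $X$
\STATE sort each piece $Q$ with an optimal decision tree for $P[Q]$
\STATE concatenate the pieces into a sorted list, and run \textsc{Insert}$(X)$ on it
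\end{algorithmic}
\end{algorithm}

\subsection{Few Elements Are Loose}

For $v\notin\Lambda$, let $I(v)$ be the open interval $(\lo(v),\hi(v))$ of the hidden order. It contains $v$. Put
$$\lambda(v):=|I(v)|,\qquad \alpha(v):=|I(v)\cap A|,\qquad \beta(v):=|I(v)\cap V'|,\qquad \hat\beta(v):=\min\{\beta(v),b\}.$$
Note that $\lambda\leq\alpha+\beta$ and $\hat\beta\leq b'$.

\begin{lemma}\label{lem:beta}
The function $\hat\beta/K$ is cheap.
\end{lemma}

\begin{proof}
Cut $V'$, taken in the hidden order, into \emph{rows} of $b'$ consecutive elements, the last row being possibly shorter. There are at most $2N/b'$ rows and as many blocks. A \emph{cell} is a nonempty intersection of a row with a block. A \emph{strand} is a nonempty intersection of a row with a greedy chain. Let $c(v)$, $\gamma(v)$ and $\tau(v)$ be the sizes of the greedy chain, the cell and the strand containing $v$. Then
$$\frac{\hat\beta}{K}=\frac{b'}{c}\cdot\frac{b'}{\gamma}\cdot\frac{c\gamma}{b'\tau}\cdot\frac{\hat\beta\tau}{Kb'}.$$
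We show that each factor is cheap, using~\eqref{eq:criterion} and $N\leq3k$. Let $C$ be a chain of $P[V']$.

\emph{First factor.} List the elements of $C$ in a given block, from the last one removed by the greedy procedure to the first. When the $i$th of them was removed, at least $i$ elements of $C$ were still present, so it has $c\geq i$. Hence the sum of $\sqrt{b'/c}$ over these elements is at most $\sum_{i\leq b'}\sqrt{b'/i}\leq2b'$. The sum over all of $C$ is at most $4N$. So $\sqrt{b'/c}$ is cheap, and so is its square.

\emph{Second factor.} The row and block indices are nondecreasing along $C$, so $C$ meets at most $4N/b'$ cells. Each cell contributes at most $b'$ to $\sum_{v\in C}b'/\gamma(v)$. This sum is thus at most $4N$.

\emph{Third factor.} In a given block, a strand is determined by its greedy chain and its cell, and contributes the product of their sizes to $\sum_vc(v)\gamma(v)/\tau(v)$. The sum over the block is therefore at most $b'^2$. The third factor sums to at most $2N$ over all of $V'$.

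\emph{Fourth factor.} A strand $T$ consists of consecutive elements of a greedy chain, and its marked elements belong to $\Lambda$. All but at most $2K$ elements $v\in T\setminus\Lambda$ lie between two consecutive marked elements $u,u'$ of $T$, in which case $I(v)\subseteq(u,u')$. The sets $(u,u')\cap V'$ are disjoint subsets of one row, and each serves fewer than $K$ elements $v$. Hence $\sum_{v\in T\setminus\Lambda}\hat\beta(v)\leq2Kb'+Kb'$. The fourth factor sums to at most $3|T|$ over $T$, and to at most $3N$ overall.
\end{proof}

\begin{lemma}\label{lem:s}
The function $\min\{s,b\}/K^2$ is cheap.
\end{lemma}

\begin{proof}
We first show that $\alpha/\beta^2$ is cheap. Fix $a\in A$, and consider the elements $v\notin\Lambda$ with $a\in I(v)$. The $i$th closest to $a$ on either side has $\beta(v)\geq i$, since $I(v)$ contains $v$ and the closer ones. So $\beta(v)^{-2}$ sums to at most $2\sum_ii^{-2}<4$ over these elements. Each of them is incomparable to $a$ in $P$, by the definition of $\lo$ and $\hi$. It follows that $\sum_{v\in C\setminus\Lambda}\alpha(v)/\beta(v)^2\leq4|A\setminus C|$ for every chain $C$, and~\eqref{eq:criterion} applies.

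We have $\min\{\lambda,b\}\leq\hat\beta^2(1+\alpha/\beta^2)$. This is trivial if $\beta\geq b$, and otherwise follows from $\lambda\leq\alpha+\beta$. By Lemma~\ref{lem:beta}, $\min\{\lambda,b\}/K^2$ is cheap.

Finally, let $i(v)$ be the rank of $v$ among the $\mu(v)$ elements outside $\Lambda$ that share $\lo(v)$. Since $\mu^\mu/\mu!\leq\exp(\mu)$, we have $\sum_v\log(\mu(v)/i(v))\leq k/\ln2$, so $\mu/i$ is cheap. Both $\delta(v)$ and $i(v)$ are at most $\lambda(v)$. Hence $\min\{s,b\}\leq\min\{\lambda,b\}\cdot\mu/i$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:loose}
We have $(|S|+|X|)\log w=O(\ell/r)$.
\end{lemma}

\begin{proof}
For the sample, $|S|\log w\leq3k\log b/K\leq3k/\log b\leq3\ell/r$.

Next we show that $|X|\leq4f(w)$. At most $f(w)$ elements are cut, and every other loose element belongs to the set $Q$ of a crowded window. Such a set has at most $w$ elements in $\Lambda$, and at most $w^2$ other elements with $\mu\leq w$. As $|Q|>3w^2$, at least a third of its elements have $\mu>w$. Each of those contributes $1$ to $f(w)$, which proves the claim.

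It remains to bound $f(w)\log w$. Fix $v\notin\Lambda$ and let $\sigma:=\min\{s(v),b\}$. The contribution of $v$ to $\sum_{\omega\in\mathcal W}f(\omega)\log\omega$ is
$$\sum_{\omega\in\mathcal W}\min\{1,\sigma/\omega\}\log\omega.$$
If $\sigma\leq K^3$, each term is at most $\omega^{-1/4}\log\omega$, and the sum is $O(1)$. Suppose that $\sigma>K^3$. The terms with $\omega\leq\sigma$ double at each step, the later terms at least halve at each step, and no term exceeds $\log\sigma$. So the sum is $O(\log\sigma)$, and $\log\sigma\leq3\log(\sigma/K^2)$.

In both cases the contribution is $O(1+\log^+(\sigma/K^2))$. By Lemma~\ref{lem:s}, $\sum_{\omega\in\mathcal W}f(\omega)\log\omega=O(\ell)$. The smallest of these $r$ terms is $O(\ell/r)$.
\end{proof}

\subsection{Counting the Comparisons}

The sample is small, but it may contain elements whose insertion costs a large part of $\ell$. We must therefore account for these together with the loose elements.

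Let $J$ be the set of $v\in S$ for which the finger $p(v)$ used by \textsc{Insert}$(S)$ lies in an earlier window than $v$. An element $v\in J$ is minimal in its piece. Indeed, if $u<_Pv$ were in the same piece, then $\lo(u)\leqslant p(v)$ would force $p(v)$ into the window of $v$. Thus, for every piece $Q$, the set $Q^\circ:=Q\setminus J$ is convex. By binary insertion,
\begin{equation}\label{eq:piece}
\opt(P[Q])\leq\opt(P[Q^\circ])+|Q\cap J|\,\lceil\log W\rceil.
\end{equation}
Let $Y:=J\cup X$ and $U:=V\setminus Y$, and define $P^*$ as in Lemma~\ref{lem:lower} for the sets $Q^\circ$. For $v\in S\cup X$, let $d(v)$ be the distance from the call to \textsc{Insert} that inserts $v$.

\begin{lemma}\label{lem:Y}
We have $\sum_{v\in Y}\log d(v)\leq\log e(P^*)+O(|Y|\log w)$.
\end{lemma}

\begin{proof}
For $v\in X$, let $p^*(v)$ be the largest $u\in V$ with $u<_Pv$. For $v\in J$, let $p^*(v)$ be the largest $u\in V\setminus X$ with $u<_Pv$. Put $x(v):=\rk(v)-\rk(p^*(v))$.

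If $v\in X$, then $p^*(v)=p(v)$ and $d(v)\leq x(v)$. If $v\in J$, let $u:=p^*(v)$. Then $\lo(u)\leqslant p(v)$, and $\lo(u)$ and $\hi(u)$ lie in one window because $u$ is not loose. So fewer than $w$ elements of $\Lambda$ lie in $(p(v),u]$, and $d(v)\leq w+x(v)$. In both cases $d(v)\leq2w\,x(v)$.

Suppose that $u<_{P^*}v$ with $v\in Y$. Since $v\notin U$, either $u<_Pv$, or $u\leqslant u'<_Pv$ for some $u'\in U$. Hence $u\leqslant p^*(v)$, provided that $v\in X$ or $u\notin X$.

Now let $C$ be a chain of $P^*$. By the previous paragraph, the intervals $(p^*(v),v]$ for $v\in C\cap X$ are pairwise disjoint and avoid $C\cap U$. The same holds for $v\in C\cap J$. Therefore
$$\sum_{v\in C\cap Y}x(v)/2\leq n-|C\cap U|=|U\setminus C|+|Y|.$$
Lemma~\ref{lem:volume}, applied to $P^*$, the chain $U$ and $R=|Y|$, gives $\sum_{v\in Y}\log x(v)\leq\log e(P^*)+O(|Y|)$.
\end{proof}

We can now bound the number $q$ of comparisons made by Algorithm~\ref{alg:main}. An element $v\in S\setminus J$ has $d(v)\leq w$, so it costs $O(\log w)$. An element $v\in Y$ costs $\log d(v)+O(\log\log4d(v))$, and
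$$\log\log4d(v)\leq\frac{\log4d(v)}{r}+\log r.$$
By Lemma~\ref{lem:insert}, these error terms add up to $O(\ell/r+|Y|\log w)$. Using~\eqref{eq:piece} and then Lemmas~\ref{lem:Y}, \ref{lem:lower} and~\ref{lem:loose}, we get
\begin{align*}
q&\leq\sum_Q\opt(P[Q^\circ])+\log e(P^*)+O\big((|S|+|X|)\log w+\ell/r\big)\\
&\leq\opt(P)+O\big((|S|+|X|)\log w+\ell/r\big)\\
&\leq\opt(P)+O(\ell/r).
\end{align*}
Since $\ell\leq\opt(P)$, this is the bound stated in Theorem~\ref{thm:main}.

\subsection{Complexity}

Blocks and pieces have at most $3b^2$ elements. There are $2^{O(b^4)}=n^{o(1)}$ labeled acyclic digraphs of this size, and the adjacency matrix of each fits in a word. For each such digraph we tabulate a greedy chain decomposition of its poset and the first comparison of an optimal decision tree, or the sorted order if the poset is a chain. The optimal comparisons are found by dynamic programming in order of decreasing number of arcs, each outcome adding one arc. The tables take time $n^{o(1)}$ to build.

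Blocks are convex in $P[V']$ and pieces are convex in $P$. So one scan of the arcs of $D'$, or of $D$, produces the matrices to be looked up. The pieces are then sorted in constant time per element and per comparison, and $q=O(\opt(P))=O(\ell)$.

The values $\lo$ and $\hi$ are computed by two passes over $D$ in topological order. All values $f(w)$ are obtained from a histogram of $\min\{s,b\}$. To choose the offset, use prefix sums to count, for each gap of $\Lambda$, the elements with $\delta<w$ whose interval spans it, and add these counts by residue modulo $w$. These steps take time $O(m+n)$. The two calls to \textsc{Insert} take time $O(m+n+\ell)$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Reaching Fredman's Bound}\label{sec:fredman}

The term $\log\log4d$ in Lemma~\ref{lem:list}(iii) is the price of not knowing the order of magnitude of $d$. To prove Theorem~\ref{thm:fredman}, we predict this magnitude, first from a flow and then from random samples.

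\subsection{A Deterministic Algorithm}

For a unit flow from $\bot$ to $\top$ in $D$, let $z_v$ be the amount passing through $v$, and put
$$\Phi(z):=\sum_{v\in B}\log\frac1{z_v}+2\sum_{a\in A}(1-z_a).$$
This is a variant of the entropy objective of~\cite{KK95}, in which the longest chain is charged linearly.

\begin{lemma}\label{lem:flow}
Some unit flow has $\Phi(z)\leq\ell+O(k)$ and $z_v\geq1/n$ for all $v\in B$.
\end{lemma}

\begin{proof}
Take a unit flow minimizing $-\sum_{v\in B}\ln z_v-\sum_{a\in A}z_a$. The minimum is finite because every vertex lies on a path from $\bot$ to $\top$. The derivative in the direction of such a path $C$ is nonnegative, which reads
$$\sum_{v\in C\cap B}\frac1{z_v}+\sum_{a\in A}(1-z_a)\leq|A\setminus C|+k.$$
Every chain is contained in such a path, so the inequality holds for all chains $C$. It gives $z_v\geq1/n$ for $v\in B$. Taking $C=A$ gives $\sum_a(1-z_a)\leq k$. Finally, Lemma~\ref{lem:volume} gives $\sum_{v\in B}\log(1/z_v)\leq\ell+k/\ln2$.
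\end{proof}

\paragraph*{Preprocessing}

Let $M$ be the power of two in $[n,2n)$. Require $z_v\geq1/M$ for $v\in B$, and replace $\log(1/z_v)$ by its linear interpolation at the powers of two. This increases $\Phi$ by at most $k$. Split each vertex into an in-copy and an out-copy, represent each linear segment by an arc between them, and scale the flow and the objective by $M$. We obtain a minimum-cost flow problem with $O(m+n\log n)$ arcs and integer data of absolute value $O(n)$.

Van den Brand et al.~\cite{BCK23} solve minimum-cost flow with $m'$ arcs and polynomially bounded integer data exactly, in deterministic time $m'^{\,1+o(1)}$. We thus find a flow with $\Phi(z)\leq\ell+O(k)$ in time $(m+n)^{1+o(1)}$.

The arcs of $D$ form a bipartite graph between out-copies and in-copies. Alternately increasing and decreasing the flow around a cycle of this graph preserves every $z_v$. By the usual cycle canceling with dynamic trees~\cite{ST83}, we reduce the support to a forest in time $O(m\log n)$. Fewer than $2n$ arcs then carry flow, and we discard the others.

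\paragraph*{Sorting}

Start from the list $A$ and insert the elements $v\in B$ in topological order. Let $p$ be the largest tail of a remaining arc entering $v$, let $x(v):=\rk(v)-\rk(p)$, and let $j:=\lfloor\log(1/z_v)\rfloor$. Starting from $p$, repeat the jump of Lemma~\ref{lem:list}(i) with parameter $j$ until $v$ is passed, and finish with Lemma~\ref{lem:list}(ii). This costs at most
$$x(v)/2^j+j+O(1)\leq2z_vx(v)+\log(1/z_v)+O(1)$$
comparisons.

As in Lemma~\ref{lem:insert}, every path $C$ of remaining arcs satisfies $\sum_{v\in C\cap B}x(v)\leq n-|C\cap A|$. Averaging over a path decomposition of the flow gives $\sum_{v\in B}z_vx(v)\leq k+\sum_{a\in A}(1-z_a)$. The total number of comparisons is therefore at most $\Phi(z)+O(k)\leq\ell+O(k)$, and the sorting phase takes time $O(n+\ell)$. This proves Theorem~\ref{thm:fredman}(a).

\subsection{A Randomized Algorithm}\label{sec:random}

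Let $t_{-1}:=1$, and $t_j:=2^{-2^j}$ for $j\geq0$. Draw nested samples $B=S_{-1}\supseteq S_0\supseteq S_1\supseteq\cdots$, where each element, independently of the others, belongs to $S_j$ with probability $t_j$.

For $v\in B$ and $j\geq0$, let $\lo_j(v)$ be the largest $u\in A\cup S_j$ with $u<_Pv$, and let $\hi_j(v)$ be the smallest $u\in A\cup S_j$ with $v<_Pu$. Put $\lambda_j(v):=\rk(\hi_j(v))-\rk(\lo_j(v))$. This variable is independent of which samples contain $v$.

\begin{lemma}\label{lem:sample}
We have $\sum_{v\in B}\E\log\lambda_j(v)\leq\ell+O(2^jk)$.
\end{lemma}

\begin{proof}
A \emph{gap} is a pair of consecutive elements of the hidden order. The interval $[\lo_j(v),\hi_j(v)]$ covers exactly $\lambda_j(v)$ gaps. Fix a chain $C$ and a gap. The $i$th closest element of $C\cap B$ on a given side of the gap can cover it only if the $i-1$ closer ones are all outside $S_j$. So the expected number of elements of $C\cap B$ covering the gap is at most $2/t_j$. It is $0$ if both ends of the gap lie in $C\cap A$, and there are at most $2(n-|C\cap A|)$ other gaps. Hence
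$$\sum_{v\in C\cap B}\E\lambda_j(v)\leq(4/t_j)(|A\setminus C|+k).$$
Apply Lemma~\ref{lem:volume} to $x(v)=t_j\,\E\lambda_j(v)/4$, and then Jensen's inequality.
\end{proof}

The algorithm first sorts $A\cup S_{j_1}$ for a suitable $j_1$, and then performs rounds $j=j_1,j_1-1,\dots,0$. In round $j$ the list is initially $A\cup S_j$. We compute $\lo_j$ and $\hi_j$ by two passes over the arcs, and insert each $v\in S_{j-1}\setminus S_j$ between $\lo_j(v)$ and $\hi_j(v)$ using Lemma~\ref{lem:list}(ii). This costs at most $\log\lambda_j(v)+O(1)$ comparisons. However $j_1$ is chosen, the expected number of comparisons in all rounds is at most
$$\sum_{j\geq0}(t_{j-1}-t_j)\big(\ell+O(2^jk)\big)=\ell+O(k).$$
It remains to choose $j_1$, and to avoid reading all the arcs in every round.

\paragraph*{Choosing the First Round}

Let $j_0$ be the least $j\geq0$ with $1/t_j\geq(m+n)/k$. For $j=j_0,j_0+1,\dots$, run \textsc{Insert}$(S_j)$ on the list $A$, and abandon it if it needs more than $2^{j_0-j}k$ comparisons. Let $j_1$ be the first index for which it finishes. These trials use at most $2k$ comparisons in all, and time $O(m+n)$ each.

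In trial $j$ we have $d(v)\leq\lambda_j(v)$. By Lemma~\ref{lem:sample}, a complete run would use $O(t_j(\ell+2^jk))$ comparisons in expectation. Markov's inequality gives $\Pr[j_1>j]=O(4^jt_j\ell/k)$ for $j\geq j_0$.

Let $G:=(m+n+\ell)/k$, and let $j^*$ be the least $j\geq0$ with $1/t_j\geq G^2$. Then $1/t_{j^*}=O(G^4)$ and $0\leq j^*-j_0=O(1+\ell/(m+n))$. For $j\geq j^*$ we have $\Pr[j_1>j]=O(t_j^{1/4})$. It follows that the trials take expected time $O(m+n+\ell)$, and that
\begin{equation}\label{eq:moment}
\E\,t_{j_1}^{-1/16}\leq t_{j^*}^{-1/16}+\sum_{j\geq j^*}t_j^{-1/8}\Pr[j_1>j]=O(G).
\end{equation}

\paragraph*{Deleting Arcs}

The first seven rounds use all of $D$. If there are more rounds, we thin out the arcs once, at the start of round $j:=j_1-7$. Write $t:=t_j=t_{j_1}^{1/128}$ and $g:=t^{-2}$. Store $\lo_j(v)$ and $\hi_j(v)$ as lower and upper bounds for each unlisted $v$, and keep only the arcs between unlisted elements.

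For each unlisted $v$, let $u_1,u_2,\dots$ be its unlisted in-neighbors in nonincreasing order of $\hi_j$. Compare $v$ with $\hi_j(u_i)$ for $i=g,2g,4g,\dots$, until $v>\hi_j(u_i)$ or $i$ exceeds the in-degree. In the first case, raise the stored lower bound of $v$ to at least $\hi_j(u_i)$, and delete the arcs $u_{i'}v$ with $i'\geq i$. The required order statistics are found by repeated linear-time selection, from the largest $i$ down, in time linear in the in-degree.

From now on, we propagate the stored bounds and the newly listed elements along the remaining arcs only. The resulting intervals are contained in those obtained from $D$. Indeed, a path of $D$ through a previously listed element is accounted for by the stored bounds. For a deleted arc $uv$, the stored upper bound of $u$ is at most the stored lower bound of $v$. So on any other path we can start from the last deleted arc for a lower bound, and from the first deleted arc for an upper bound.

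To analyze this step, define for every $i\geq0$ the number $R_i$ of pairs $u,v\in B\setminus S_i$ with $u<_Pv<\hi_i(u)$. For fixed $u$, scan its successors in $P$ that lie in $B$, in the hidden order. Only those preceding the first member of $S_i$ can count. Their number is dominated by a geometric variable with second moment at most $2/t_i^2$. By Minkowski's inequality, $\E R_i^2\leq2k^2/t_i^2$, and hence
$$\xi:=\sum_{i\geq0}t_i^2R_i/k\quad\text{satisfies}\quad\E\xi^2=O(1).$$

If the test at index $i$ finds $v<\hi_j(u_i)$, then $v$ is the upper element of at least $i$ pairs counted by $R_j$. The deletion step therefore uses at most $k+R_j/g\leq k(1+\xi)$ comparisons, which is $O(k)$ in expectation. It leaves at most $kg+2R_j\leq kg(1+2\xi)$ arcs.

There are $j+1\leq1/t$ rounds left, so their passes take total time $O(kt^{-3}(1+\xi))$. Since $t^{-6}\leq t_{j_1}^{-1/16}$, the Cauchy--Schwarz inequality and~\eqref{eq:moment} bound the expectation of this time by $O(kG)=O(m+n+\ell)$. This proves Theorem~\ref{thm:fredman}(b).\qed

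\section*{Final Remarks}

The error term in Theorem~\ref{thm:main} decays very slowly, and the algorithm is not meant to be practical. Its sorting phase also reads all the arcs of $D$. We do not know whether the same number of comparisons can be combined with the linear preprocessing and $O(\log e(P))$ sorting time of~\cite{R26}. Nor do we know whether Theorem~\ref{thm:fredman}(b) can be derandomized with no loss in time. Finally, the supremum of $\opt(P)/\log e(P)$ remains unknown. Theorem~\ref{thm:main} shows that, whatever its value, it can be approached arbitrarily closely in optimal time.

\begin{thebibliography}{99}

\bibitem{ACPP26} M. Aires, S. H. Chan, I. Pak, and G. Panova. Breaking the infinite barrier in the $\frac13$--$\frac23$ conjecture. arXiv:2609.30888, 2026.

\bibitem{BDF05} M. A. Bender, E. D. Demaine, and M. Farach-Colton. Cache-oblivious B-trees. \emph{SIAM J. Comput.} 35:341--358, 2005.

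\bibitem{BY76} J. L. Bentley and A. C. Yao. An almost optimal algorithm for unbounded searching. \emph{Inform. Process. Lett.} 5:82--87, 1976.

\bibitem{BCK23} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, and A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. In \emph{Proc. FOCS}, 2023.

\bibitem{BFT95} G. R. Brightwell, S. Felsner, and W. T. Trotter. Balancing pairs and the cross product conjecture. \emph{Order} 12:327--349, 1995.

\bibitem{CFJJM13} J. Cardinal, S. Fiorini, G. Joret, R. M. Jungers, and J. I. Munro. Sorting under partial information (without the ellipsoid algorithm). \emph{Combinatorica} 33:655--697, 2013. arXiv:0911.0086.

\bibitem{D89} P. F. Dietz. Optimal algorithms for list indexing and subset rank. In \emph{Proc. WADS}, 1989.

\bibitem{F76} M. L. Fredman. How good is the information theory bound in sorting? \emph{Theoret. Comput. Sci.} 1:355--361, 1976.

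\bibitem{HHIRTT25} B. Haeupler, R. Hlad\'ik, J. Iacono, V. Rozho\v{n}, R. E. Tarjan, and J. T\v{e}tek. Fast and simple sorting using partial information. In \emph{Proc. SODA}, 3953--3973, 2025.

\bibitem{HRR25} I. van der Hoog, E. Rotenberg, and D. Rutschmann. Simpler optimal sorting from a directed acyclic graph. In \emph{Proc. SOSA}, 2025. arXiv:2407.21591.

\bibitem{HR24} I. van der Hoog and D. Rutschmann. Tight bounds for sorting under partial information. In \emph{Proc. FOCS}, 2024. arXiv:2404.08468.

\bibitem{IKR81} A. Itai, A. G. Konheim, and M. Rodeh. A sparse table implementation of priority queues. In \emph{Proc. ICALP}, 1981.

\bibitem{KK95} J. Kahn and J. H. Kim. Entropy and sorting. \emph{J. Comput. System Sci.} 51:390--399, 1995.

\bibitem{KS84} J. Kahn and M. Saks. Balancing poset extensions. \emph{Order} 1:113--126, 1984.

\bibitem{KKT95} D. R. Karger, P. N. Klein, and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{J. ACM} 42:321--328, 1995.

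\bibitem{P06} M. Peczarski. The Gold Partition Conjecture. \emph{Order} 23:89--95, 2006.

\bibitem{PR02} S. Pettie and V. Ramachandran. An optimal minimum spanning tree algorithm. \emph{J. ACM} 49:16--34, 2002.

\bibitem{R26} D. Rutschmann. Sorting under partial information with optimal preprocessing time via unified bound heaps. arXiv:2604.12653, 2026.

\bibitem{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26:362--391, 1983.

\end{thebibliography}

\appendix

\section{The List Structure}\label{app:list}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Let $\Delta:=\lceil\sqrt{\log n}\,\rceil$, and pad the list with $\Delta^4$ copies of $\top$. Store it at the leaves of a sequence of trees of height $4$, whose internal nodes have between $\Delta$ and $2\Delta$ children. A node of height $i$ then has between $\Delta^i$ and $16\Delta^i$ leaves.

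The children of a node are kept in an array in order of arrival. Their left-to-right order is a permutation of $o(\log n)$ bits, packed in one word. As in~\cite{D89}, table lookup gives the rank of a child, selects a child by rank, and inserts a child, each in constant time. An overfull node is split in time $O(\Delta)$, and there are $O(n/\Delta)$ splits in all.

The roots are kept in a packed-memory array~\cite{IKR81,BDF05}. This structure stores a sequence in order in an array, with $O(1)$ empty cells between consecutive items, and supports insertions in amortized time $O(\log^2n)$. There are $O(n/\Delta^4)=O(n/\log^2n)$ roots, so the total time is $O(n)$. Two leaves are ordered by the positions of their roots and the ranks of their ancestors.

(i) Let $i\leq4$ be the largest height with $\Delta^i\leq2^j$. From the ancestor of $p$ at height $i$, move right by $\Theta(2^j/\Delta^i)$ nodes, and by at least $2^j/\Delta^i+1$. Return the first leaf of the node reached, or $\top$ if the list ends. For $i<4$ the move crosses $O(1)$ parents, and for $i=4$ it is an index computation in the array.

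(ii) We may assume $d\geq2$. Let $i\leq4$ be the largest height at which some node has all its leaves strictly between $p$ and $q$. Then $\Delta^i\leq d$, and $[p,q]$ meets $O(d/\Delta^i)$ nodes of height $i$. If $i<4$, these nodes have at most two parents. If $i=4$, they lie in $O(d/\Delta^4)$ consecutive cells of the array. Perform a binary search on their first leaves, and then descend, with one binary search among the children at each level. This uses at most $\log(d/\Delta^i)+i\log(2\Delta)+O(1)=\log d+O(1)$ comparisons.

(iii) We use unbounded search~\cite{BY76}. Let $p_j$ be the element returned by (i) for $p$ and $j$. If $v<p_0$, apply (ii) to $p$ and $p_0$. Otherwise, test $j=1,2,4,8,\dots$ until $v<p_j$, and then bisect on $j$ to find an index with $p_{j-1}<v<p_j$. This takes $O(\log\log4d)$ comparisons. Now $d\geq2^{j-1}$, and $p_j$ is at distance $O(2^j)=O(d)$ from $p$. We finish by applying (ii) to $p$ and $p_j$.
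\end{proof}

\end{document}
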